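\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\CC}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\DD}{\mathbb D}
\newcommand{\ep}{\varepsilon}\newcommand{\vp}{\varphi}\newcommand{\om}{\omega}
\newcommand{\dbar}{\bar\partial}\newcommand{\cL}{\mathcal L}\newcommand{\KK}{\mathsf K}
\newcommand{\reg}{\mathrm{reg}}\newcommand{\dv}{\operatorname{div}}
\newcommand{\fu}{\mathfrak u}\newcommand{\fc}{\mathfrak c}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcoro}[bigthm]{Corollary}

\begin{document}
\title[Singular Kähler--Einstein metrics after alteration]{Regularity of singular
Kähler--Einstein metrics after alteration}
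\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X\to Y$ be a projective family of klt varieties which are Calabi--Yau or
canonically polarized. We prove that for every $k$, locally over $Y$, the potential
of the relative Kähler--Einstein metric becomes of class $\mathcal C^k$ on an
alteration of $X$. This holds everywhere, including over the singular points of the
fibers and across the fibers where the family degenerates. As a consequence, the
Ricci-flat metrics of any polarized degeneration of Calabi--Yau manifolds with klt
limit converge at a polynomial rate on the regular part, together with all their
logarithmic derivatives in the parameter.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

In a smooth family, the Kähler--Einstein metrics of the fibers vary smoothly by the
implicit function theorem. Birational geometry leads to singular fibers, where this
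tool is missing. Cao, Guenancia and P\u aun \cite{CGP} met this obstacle for fiber
spaces of Kodaira dimension zero. Once the pluricanonical system has base points,
they obtain a Lipschitz bound, valid over general points of the base and away from
the base locus. Here we work on the minimal or canonical models of the fibers, and
we prove regularity to any order on the whole total space.

\subsection*{Main results}
Let $Y$ be a smooth quasi-projective variety and $X\subset\PP^N\times Y$ a closed
subvariety. Assume that $p:X\to Y$ is flat, with irreducible klt fibers of dimension
$n$. Assume also that $mK_{X/Y}\sim m\lambda L$, where $L=\mathcal O(1)$, $m\ge1$
and $\lambda\in\mathbb Q_{\ge0}$. Locally on the base, every polarized family of klt
Calabi--Yau varieties or of canonically polarized klt varieties with $K_{X/Y}$
$\mathbb Q$-Cartier has this form.

Let $\theta$ be the Fubini--Study form, $\Omega$ a generator of
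$mK_{X/Y}-m\lambda L$, and $\mu=|\Omega|^{2/m}$. By \cite{EGZ}, each fiber carries a
unique bounded $\theta$-psh solution of
$$\om_y^n=e^{\lambda\vp_y+c_y}\mu_y,\qquad \om_y=\theta+i\partial\dbar\vp_y .$$
We take $c_y=0$ if $\lambda>0$, and $\int\vp_y\,\mu_y=0$ if $\lambda=0$. Then
$\operatorname{Ric}\om_y=-\lambda\om_y$. The $\vp_y$ define a function $\vp$ on $X$.
An \emph{alteration} is a projective, surjective, generically finite morphism.

\begin{bigthm}\label{A}
For every integer $k$ and every compact set $\KK\subset Y$, there is an alteration
$\pi:X'\to X$, with $X'$ smooth, such that $\vp\circ\pi$ is of class $\mathcal C^k$
in a neighborhood of the preimage of $\KK$.
\end{bigthm}

When $Y$ is a point, this says that the singular Kähler--Einstein metric pulls back
to a semipositive form with any prescribed number of derivatives. In this respect
arbitrary klt singularities behave like quotient singularities. Ramification is
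necessary: at a node of a smoothable Calabi--Yau threefold a local potential is
asymptotic to $|z|^{4/3}$ \cite{HS}, so no birational model works for $k=2$.

Theorem \ref{A} is deduced from the following uniform estimate.

\begin{bigthm}\label{B}
For every $k$ and $\KK$, there are a dense Zariski open set $X_k\subset X$ and a
constant $C$ such that every holomorphic disk $\gamma:\DD\to X_k\cap p^{-1}(\KK)$
satisfies $\|\vp\circ\gamma\|_{\mathcal C^k(\DD_{1/2})}\le C$.
\end{bigthm}

The next consequence is of interest already for smooth general fibers.

\begin{bigcoro}\label{C}
Assume that $Y$ is a curve, with local coordinate $t$, and let $(z,t)$ be
coordinates near a smooth point of $X_0$. There is $\alpha>0$ such that for all
$a,b,j$, locally uniformly in $z$,
$$(t\partial_t)^a(\bar t\partial_{\bar t})^b\nabla_z^j\big(\vp(z,t)-\vp(z,0)\big)
=O(|t|^\alpha)\qquad(t\to0).$$
\end{bigcoro}

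Our alteration depends on $k$, and we do not treat boundary divisors. The metrics of
\cite[Thm.~C]{CGP} lie in Kähler classes of non-minimal models, and they are not
covered either.

\subsection*{Previously known results}
Tangent cones of non-collapsed limits are described by Donaldson and Sun
\cite{DS2}. Finer asymptotics were obtained when the singularity is modeled on its
tangent cone, by Hein--Sun \cite{HS} and Chiu--Székelyhidi \cite{CS}. For arbitrary
klt singularities, Guo, Song and Sturm \cite{GSS1} proved that the metric is RCD,
after Székelyhidi \cite{Sz}. We use this in an essential way. Hölder estimates in
this setting are studied in \cite{GSS2}.

In families, uniform bounds are due to Di Nezza, Guedj and Guenancia \cite{DGG}, and
convergence under Calabi--Yau smoothings to Rong and Zhang \cite{RZ}. Low order
transverse estimates are proved in \cite{Gue,CGP}, and the problem of higher
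derivatives is raised in \cite[\S7.2]{Gue}. A preprint of Tsuji \cite{Ts} asserts
that relative canonical measures are smooth on a Zariski open set. That statement
does not concern the singular points or the degenerate fibers, and we do not use it.

\subsection*{Main steps of the proof}
We discard the region where the curvature scale is below $r$, and we allow losses
$r^{-\ep}$. The errors due to the truncation are $O(r^\alpha)$, with $\alpha$
independent of $\ep$.

\noindent$\bullet$ Over a disk in a suitable Zariski open set, we represent the
Kodaira--Spencer class by a form of size $r^{-\ep}$ in the Kähler--Einstein norm. To
do so we encode the geometry of a fiber by a tree of polynomial data of bounded
depth, and we move the tree by S\l odkowski's theorem. This is inspired by
Mostowski's Lipschitz stratifications \cite{Mo} and by the triangular
trivializations of Parusiński and P\u aunescu \cite{PP}.

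\noindent$\bullet$ A Schauder estimate with arbitrarily small loss shows that the
metric varies at rate $r^{-\ep}$. It rests on the analysis of harmonic $1$-forms on
cones, as in \cite{HS,CS}. We obtain almost isometric trivializations of the family
over disks of radius $r^{4\ep}$.

\noindent$\bullet$ Higher derivatives of these trivializations are not controlled.
We therefore make $t$ and $\bar t$ independent and solve the complexified
Monge--Ampère equation. The solution is almost holomorphic in the parameters, and
Cauchy's estimates give Theorem \ref{B}.

\subsection*{Organization of the paper}
In \S\ref{s1} we collect uniform properties of the fibers, and in \S\ref{s2} we
prove the linear estimates. The first two steps are carried out in \S\ref{s3} and
\S\ref{s4}. The third step and the proofs of the main results are in \S\ref{s5}.

\section{Geometry of the fibers}\label{s1}

\subsection{Setting}
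Klt curves are smooth, so we assume $n\ge2$. We write $Z=X_y$ with $y\in\KK$. All
constants are uniform in $y$. Lengths, balls and integrals refer to $\om=\om_y$.
The trace is $\Lambda$, and $\Delta=\Lambda i\partial\dbar$. The parameter $\ep$ is
small, and $r$ is small in terms of $\ep$. The positive constants $C,c,\alpha$ may
change from line to line. \emph{Those which occur in exponents never depend on
$\ep$.}

Put $\delta=\theta^n/\mu$. Then $\delta\asymp|\mathfrak n|^{2/m}$, where the ideal
$\mathfrak n$ is defined by the image of $(\Omega^n_{X/Y})^{\otimes m}$ in
$\mathcal O(mK_{X/Y})$. Where $\delta\ne0$, the sheaf $T_Z$ is locally free. So
$\delta$ vanishes exactly at the singular points of the fibers
\cite[Thm.~6.1]{GKKP}. By \L ojasiewicz's inequality, near a point of
$\{\delta>r\}$ the family is a graph over a ball of radius $r^C$, with derivatives
bounded by powers of $1/r$.

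\begin{theo}[\cite{GSS1}, {\cite[\S4, \S6]{Sz}}]\label{rcd}
The completion of $(Z^\reg,\om)$ is a non-collapsed $RCD(-C,2n)$ space homeomorphic
to $Z$. The set $Z\setminus Z^\reg$ has Hausdorff dimension at most $2n-4$, and the
volume density at its points is at most $1-c(n)$.
\end{theo}

The RCD property is from \cite{GSS1}, and the other statements are derived from it
in \cite{Sz}. We freely use the Sobolev, Poincaré and segment inequalities on such
spaces, and the gradient estimate for the Poisson equation \cite{Ji}.

\begin{lemm}
We have $|\vp_y|+|c_y|+\operatorname{diam}Z\le C$.
\end{lemm}

\begin{proof}
We follow \cite{DGG,FGS1}. First, $\int_Z\delta^{-\alpha}\mu\le C$. Indeed, all
pairs $(X_y,\mathfrak n^{\alpha/m})$ are klt for small $\alpha$. After modifying
$Y$, \cite{AK} gives a smooth model of $X$ which is toroidal over an snc pair
$(Y,D)$, and on which $\mathfrak n$ and $\Omega$ are monomial. In a monomial chart
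the integral is at most $C\int e^{-2A}$, taken over a fiber of the map of cones,
where $A$ is the log discrepancy of $(X,p^*D,\mathfrak n^{\alpha/m})$. By inversion
of adjunction $A\ge0$, and $A$ vanishes only on monomial valuations along the strata
of $p^*D$. These form a face which injects into the cone of the base, so the
integral is bounded.

Next, $\int_Ze^{-\alpha\psi}\theta^n\le C$ if $\psi$ is $\theta$-psh and
$\sup\psi=0$. Take a finite linear projection $Z\to\PP^n$. Up to bounded functions,
the maximum and the sum of $\psi$ over its fibers are quasi-psh. The maximum shows
that $\sup_U\psi\ge-C$, where $U$ is the preimage of a ball avoiding the branch
locus. As $Z^\reg$ is connected, $\int_U\psi\,\theta^n\ge-C$. So Skoda's estimate on
$\PP^n$ applies to the sum. Finitely many projections suffice.

The bounds for $\vp_y$ and $c_y$ follow from \cite[Thm.~A]{DGG} and Jensen's
inequality. Let $B$ be a unit ball of volume $v$. Multiply $\om^n$ by $v^{-\alpha}$
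on $B$ and renormalize. The density remains bounded in some $L^{1+c}(\theta^n)$, so
the corresponding $\om$-psh potential $\psi$ is uniformly bounded. On $B$ we have
$\Delta\psi\ge cv^{-\alpha/n}-n$. Testing against a cut-off function with bounded
Laplacian gives $v\ge c$, hence the diameter bound.
\end{proof}

\subsection{The regularity scale}
Let $\sigma(x)$ be the supremum of the $s\le1$ such that $B(x,s)\subset Z^\reg$ and
$|\mathrm{Rm}|\le s^{-2}$ on $B(x,s)$. This function is $1$-Lipschitz. The ball
$B(x,c\sigma(x))$ has holomorphic coordinates with scale-invariant bounds. We put
$U_s=\{\sigma>s\}$ and $\Sigma_s=\{\sigma\le3s\}$.

\begin{lemm}\label{vol}
For $q<4$ and $s\le\rho\le1$, we have
$\operatorname{vol}(\Sigma_s\cap B(x,\rho))\le C_q(s/\rho)^q\rho^{2n}$.
\end{lemm}

\begin{proof}
By the density gap and \cite{An}, a small ball $B(x,\rho)$ of almost Euclidean
volume has $\sigma(x)\ge c\rho$. So blow-up sequences converge smoothly on the
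regular part of the limit. Limits have no boundary \cite{BNS}. If
$\mathbb R^{2n-2}\times C(S^1)$ is a limit, we argue as in \cite{CCT}. A generic
level set of a harmonic splitting map misses $Z\setminus Z^\reg$. So a loop around
the edge bounds a surface of bounded area in $Z^\reg$. The holonomy of $K_Z$ along
the loop tends to $1$, and the angle is $2\pi$. Hence in a limit
$\mathbb R^{2n-3}\times C(S)$, the surface $S$ is smooth, oriented and of curvature
one, and the limit is Euclidean. Quantitative stratification \cite{CN,ABS} concludes.
\end{proof}

We usually take $q=7/2$. Every ball of radius $\rho\le1$ meets $U_{c\rho}$. Fix
cut-offs $\chi_s$ supported in $U_{2s}$, equal to $1$ on $U_{3s}$, with
$|\nabla^j\chi_s|\le C_js^{-j}$. We shall use three consequences of the lemma.
\begin{itemize}
\item[(R)] A nonnegative subsolution on the regular set which is locally in $L^6$ is
a weak subsolution everywhere, since $\|\nabla\chi_s\|_{L^3}\to0$. Thus it satisfies
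the mean value inequality. This also holds on blow-up limits.
\item[(P)] Two points of $U_r$ at distance $d$ are joined in $U_{r^C}$ by a path of
length at most $3d$. Indeed, by the segment inequality most geodesics between their
$r/4$-balls stay in $U_{r^C}$.
\item[(H)] For $1<q\le3$, we have $\|f\|_{L^q(\Sigma_s)}\le Cs\|f\|_{W^{1,q}}$.
Indeed, by Poincaré's inequality the difference of the averages of $f$ at scales
$\rho\ge s$ and $2\rho$ contributes $C\rho(s/\rho)^{7/(2q)}\|\nabla f\|_{L^q}$.
\end{itemize}
The Chern--Lu inequality gives $\Delta(\log\Lambda\theta-C\vp)\ge-C$, and
$\Lambda\theta$ is bounded in $L^1$. Apply (R) to a small power of
$e^{-C\vp}\Lambda\theta$, and then use $\Delta\vp=n-\Lambda\theta$. We get
\begin{equation}\label{grad}
\theta\le C\om,\qquad|\nabla\vp|\le C.
\end{equation}

\subsection{Holomorphic charts}

\begin{lemm}\label{hor}
Let $y\in Z$ and let $\rho$ be small.
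\begin{itemize}
\item[(i)] There is a holomorphic map $z:B(y,3\rho)\to\CC^n$ with $z(y)=0$ and
$|z|\le C$, which maps a neighborhood $V\subset B(y,\rho)$ of $y$ properly and with
finite fibers onto the unit ball.
\item[(ii)] Let $f$ be holomorphic on $B(y,\rho)$ and let $x,x'\in B(y,\rho/4)$ be
regular. There is $f'$ holomorphic on $B(y,2\rho)$, with the same $1$-jets at $x$
and $x'$, such that $\sup|f'|\le C\sup|f|$. It is a quotient of sections of $L^k$
with $k\asymp\rho^{-2}$, whose denominator has norm $\asymp1$ on that ball.
\end{itemize}
\end{lemm}

\begin{proof}
The partial $\mathcal C^0$ estimate holds at all scales. That is, for every multiple
$k$ of some $k_0$ and every $x$, the Bergman peak section $s_x$ of $L^k$ satisfies
$$|s_x(x)|=1,\qquad|s_x|+k^{-1/2}|\nabla s_x|\le Ce^{-c\sqrt k\,d(x,\cdot)}.$$
This is the grafting argument of \cite[\S3.2]{DS1}, applied to the spaces $(Z,j\om)$
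with $j\ge1$; compare \cite[\S6]{Sz} and \cite[Thm.~1.3]{FGS2}. It needs smooth
convergence and cut-offs on limit cones (Lemma \ref{vol}), Hörmander's estimate on
$Z^\reg$, and Moser's bounds for $|s|$ and $|\nabla s|$ (from (R) and
\eqref{grad}). The decay is the Agmon estimate attached to Hörmander's inequality.

Fix $A$ large and take $k\approx A\rho^{-2}$. A power of a peak section of level
about $\rho^{-2}/A$ gives $s_0\in H^0(L^k)$ with $|s_0|\asymp1$ on $B(y,3\rho)$. Let
$(y_j)$ be a $ck^{-1/2}$-net of the annulus $\{\rho/2\le d(y,\cdot)\le\rho\}$. For
$x\in B(y,\rho/4)$, subtract from each $s_{y_j}$ the multiple of $s_x$ which makes
it vanish at $x$. The resulting tuple $S_x$ is bounded on $Z$, and $|S_x|\ge c$ on
the annulus.

The map $S_y/s_0$ on $B(y,\rho)$ is thus proper over a ball of radius $c$. It is
finite there because $\{s_0\ne0\}$ is affine. The images have bounded volume, so by
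Bishop's compactness theorem some linear projection to $\CC^n$ is proper over a ball
of definite size. This gives (i). For (ii), cut off $fs_0^{2n+3}$ in the annulus,
solve the $\dbar$-equation with weight $(n+1)\log(|S_x|^2|S_{x'}|^2)$, and divide by
$s_0^{2n+3}$.
\end{proof}

Start from coordinates on $B(x,cs)$, where $s\le\min(\sigma(x),\rho)$, and iterate
(ii). We obtain
\begin{equation}\label{car}
f:B(x,4\rho)\to\CC^n,\qquad|f|\le1,\qquad\rho\,|df_x(\xi)|\ge c(s/\rho)^C|\xi|.
\end{equation}
In the same way we can start from a function separating two given points. At scale
$\rho\asymp1$ these functions are quotients of polynomials with bounded degrees and
coefficients. Hence
\begin{equation}\label{poly}
\om\le C\sigma^{-C}\theta,\qquad d\le Cd_{\PP^N}^{\,\alpha},\qquad
\delta\ge c\sigma^C,\qquad\sigma\ge c\delta^C.
\end{equation}
The last bound follows from $c\theta\le\om\le C\delta^{-1}\theta$ and Calabi's
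interior estimates. So, at the cost of replacing $r$ by a power of $r$, we may pass
freely between $U_r$ and $\{\delta>r\}$.

\begin{lemm}\label{chart}
The proper map $z:V\to\{|\zeta|<1\}$ can be chosen with $z(y)=0$,
$|\nabla z|\le C/\rho$ and degree at most $C$, and so that
$J=\rho^n|dz_1\wedge\dots\wedge dz_n|$ satisfies
$\sup_{B(x,s)}J\ge c(s/\rho)^C$ for all $x\in V$ and $s\le\rho/4$.
\end{lemm}

\begin{proof}
Add to $z$ a small fixed multiple of a random map $G$, whose components are
independent Gaussian series in the Bergman space of $B(y,2\rho)$ with normalized
volume. With probability at least $3/4$, $|G|\le C$ on $B(y,3\rho/2)$. Then the new
map is proper over the half ball, and we translate and rescale it. At a point of
$U_{cs}$, the covariance of $\rho\,dG_i$ is at least $c(s/\rho)^C$ by \eqref{car}.
So the probability that $J\le a(s/\rho)^C$ there is at most $Ca^{1/n}$. For each
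dyadic $s$, some $C(\rho/s)^{2n}$ such points form an $s/2$-net. A union bound
concludes. The degree is at most $C\rho^{-2n}\int_VJ^2\le C$.
\end{proof}

\begin{lemm}\label{hold}
The function $\vp$ is Hölder continuous on $p^{-1}(\KK)$.
\end{lemm}

\begin{proof}
On each fiber this follows from \eqref{grad} and \eqref{poly}. Let $y,y'$ be at
distance $h$, with $c_{y'}\ge c_y$, and let $r$ be a small power of $h$. The nearest
point projection $G:U_r\to X_{y'}$ is $h^{1/2}$-close to the inclusion in
$\mathcal C^3$. By the arithmetic-geometric mean inequality,
$w=\vp_{y'}\circ G-\vp_y$ satisfies $\Delta w\ge\lambda w-r^2$.

If $\lambda>0$, testing against $\chi_r^2w_+$ gives
$\|\chi_rw_+\|_{L^2}\le Cr^{3/4}$, and we can exchange $y$ and $y'$. If $\lambda=0$,
testing against $\chi_r^2(w+C)$ gives $\|\nabla(\chi_rw)\|_{L^2}\le Cr^{3/4}$, and
we use Poincaré's inequality and the normalization. Since
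$|\nabla w|\le C\sigma^{-C}$, in both cases $|w|\le h^\alpha$ on $U_{h^\alpha}$.
Every point of $Z$ lies within $Ch^\alpha$ of this set.
\end{proof}

\section{Linear estimates}\label{s2}

In the equations below, $c_*=0$ if $\lambda>0$, and $c_*$ is an unknown constant if
$\lambda=0$. By the boundedness of the Riesz transform \cite{JLZ} and the spectral
gap, for $1<q<\infty$ we can solve
\begin{equation}\label{riesz}
\Delta u-\lambda u-c_*=f,\qquad\|u\|_{W^{1,q}}+|c_*|\le C_q\|f\|_{W^{-1,q}}.
\end{equation}
The solution is unique, with $\int u=0$ when $\lambda=0$. We fix a small
$\kappa=\kappa(n)\le1/(12n)$.

\subsection{A Schauder estimate with small loss}
For a $2$-form, put $P\beta=(\beta^{2,0},\beta^{0,2},\Lambda\beta)$. Fix $A\ge2$,
and let $\|\cdot\|$ be the $\mathcal C^{1/2}$ norm for the metric rescaled so that
$r^A$ becomes the unit of length.

\begin{prop}\label{sch}
Let $a$ be a complex $1$-form of class $\mathcal C^{1,1/2}$ on $U_r$, and let
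$\beta=da$. Suppose that $P\beta=E\beta+f$, where $E$ is a bundle map with
$\|E\|\le c(\ep,A)$. Then
$$\|\beta\|_{U_{r^\kappa}}\le r^{-\ep}\big(\|f\|+\|a\|_{L^6}\big).$$
\end{prop}

\begin{proof}
Assume $\|f\|+\|a\|_{L^6}=1$. Subtract an exact form from $\chi_ra$ to get a bounded
coclosed form $a'$ with $\|a'\|_{L^2}\le C$, and put $\beta'=da'$. The form
$*\beta'+\beta'\wedge\om^{n-2}/(n-2)!$ depends only on $P\beta'$. So the Hodge
Laplacian of $a'$ equals $d^*\Phi$, where
\begin{equation}\label{Phi}
|\Phi|\le C\big(1+|E||\beta'|+|\nabla\chi_r||a|\big),\qquad
\big\||\nabla\chi_r|\,a\big\|_{L^2}\le Cr^{1/6}.
\end{equation}
Fix $x\in Z$. Let $[\,\cdot\,]_\rho$ be the quadratic mean on $B(x,\rho)$, and put
$e(\rho)=\rho^{-1}\inf[a'-dh]_\rho$, where $h$ is harmonic on that ball. Only the
Ricci curvature enters Bochner's formula on $1$-forms, and the cut-offs $\chi_s$
justify integration by parts for locally bounded forms. So Caccioppoli's inequality
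holds for $a'-dh$, and
\begin{equation}\label{cac}
[\beta']_{\rho/2}\le C\big(e(\rho)+[\Phi]_\rho\big).
\end{equation}

\noindent\textit{Step 1. Decay at conical scales.} We claim that there are
$\vartheta,\eta>0$ with the following property. If $\rho\le\eta$, if $B(x,\rho)$ is
$\eta\rho$-close to a ball centered at the vertex of a cone, and if
$[\Phi]_\rho\le\eta e(\rho)$, then $e(\vartheta\rho)\le\vartheta^{-\ep/2}e(\rho)$.

Otherwise let $\eta\to0$, rescale to $\rho=1$, and normalize almost minimizers
$a'-dh$. They converge in $L^2_{\rm loc}$ to a locally bounded, harmonic, coclosed
form $b$ on the unit ball of a Ricci-flat cone. Separation of variables for the
connection Laplacian gives $b=\sum b_\gamma$. The $b_\gamma$ are locally bounded,
coclosed, orthogonal on spheres, and homogeneous of growth $\gamma\ge0$.

Let $R$ be the Euler field and $h_\gamma=b_\gamma(R)/(\gamma+1)$. Since
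$\nabla R=\mathrm{id}$, this function is harmonic, hence locally Lipschitz. The form
$b_\gamma-dh_\gamma$ is tangential. Its restriction $b'$ to the link is bounded and
coclosed, with Hodge eigenvalue $\nu=(\gamma+1)(\gamma+2n-3)$. Bochner's formula on
the link gives
$$\nu\int|b'|^2=\int|db'|^2\le2\int|\nabla b'|^2=2(\nu-2n+2)\int|b'|^2 .$$
So $b'=0$ unless $\nu\ge4n-4$, that is, unless $\gamma\ge1$. With
$h=\sum_{\gamma<1}h_\gamma$ we get $[b-dh]_\vartheta\le C(n)\vartheta$. By
\cite{AH}, $h$ is a $W^{1,2}$ limit of harmonic functions on the approximating
balls. This is a contradiction if $\vartheta$ is small.

\noindent\textit{Step 2. Iteration.} We always have
$e(\vartheta\rho)\le Ce(\rho)$. By volume monotonicity, all but a bounded number of
the scales $\vartheta^j$ are conical. Hence
$$\rho^\ep e(\rho)\le C\Big(1+\sup_{\rho\le\rho'\le1}\rho'^\ep[\Phi]_{\rho'}\Big).$$
Let $H$ be the supremum of $\rho^\ep[\beta']_\rho$ over all $x$ and all
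$\rho\in[r^{2\kappa},1]$. By \eqref{Phi} and \eqref{cac}, $H\le C(1+\|E\|H)$, so
$H\le C$. If $x\in U_{r^\kappa}$, the ball $B(x,r^{2\kappa})$ is almost Euclidean.
There we apply to the system $d\beta=0$, $d^*\beta=d^*\Phi$ the interior $L^q$
estimate with $q\ge2nA/\ep$, and then the Schauder estimate at scale $r^A$. The term
$E\beta$ is absorbed in both. We get $\|\beta\|\le Cr^{-2\ep}$, and $\ep$ was
arbitrary.
\end{proof}

\subsection{Two uniqueness statements}

\begin{lemm}\label{uniq}
Let $w$ solve on $U_s$ an equation $\dv(\mathsf A\nabla w)=q\,(\lambda w+c_*)$ whose
complex coefficients are uniformly close enough to those of
$\Delta w=\lambda w+c_*$. Assume that $w$ is the sum of a function bounded by $M$
and a function of norm at most $M$ in $W^{1,3}(Z)$. Then, after subtracting a
constant from $w$ if $\lambda=0$,
$$|c_*|+\sup_{U_{s^\kappa}}|w|+\|\nabla w\|_{L^{4n}(U_{s^\kappa})}\le Cs^{1/4}M.$$
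\end{lemm}

\begin{proof}
By Lemma \ref{vol} and (H), $\|w\nabla\chi_s\|_{L^2}\le Cs^{1/2}M$. If $\lambda=0$,
testing against $\chi_s^2$ gives $|c_*|\le Cs^{3/4}\|\chi_s\nabla w\|_{L^2}$.
Testing against $\chi_s^2\bar w$ then gives
$\|\nabla(\chi_sw)\|_{L^2}+\lambda\|\chi_sw\|_{L^2}\le Cs^{1/2}M$. We conclude by
Poincaré's inequality and interior $W^{1,4n}$ estimates on balls of radius
$cs^\kappa$.
\end{proof}

\begin{lemm}\label{liou}
Let $a$ be a smooth $\dbar$-closed $(0,1)$-form on $Z^\reg$. If $\lambda=0$, assume
that $\Lambda da$ is constant. If $\lambda>0$, assume that $a=i\dbar w$ with
$\Delta w=\lambda w$. If $a$ and $\lambda w$ are $O(r^{-\ep})$ in $L^2(U_r)$ with
$\ep<\ep(n)$, then $da=0$.
\end{lemm}

\begin{proof}
Let $\lambda>0$ and $f\in\mathcal C^\infty_c(Z^\reg)$. Solve
$(\Delta-\lambda)\psi=f$, with $\psi$ Lipschitz. Integration by parts gives
$|\int\chi_rwf|\le C\int|\nabla\chi_r|(|w|+|a|)\to0$, so $w=0$.

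Let $\lambda=0$. Testing against $\chi_r$ shows that $\Lambda da=0$. Thus
$\nabla^{1,0}a$ is trace-free and $\nabla^{0,1}a$ is symmetric. This gives
$\Delta|a|^2=|\nabla a|^2$ and
$|\partial|a|^2|^2\le(2-\frac1n)|a|^2|\nabla a|^2$. So
$\Delta|a|^{1-\alpha}\ge c|a|^{-1-\alpha}|\nabla a|^2$ for some $\alpha=\alpha(n)$.
On the other hand,
$\int|a|^{1-\alpha}|\Delta\chi_r|\le Cr^{-2-\ep+q(1+\alpha)/2}$, which tends to zero
for $q$ close to $4$. Hence $\nabla a=0$.
\end{proof}

\subsection{Almost holomorphic vector fields}

\begin{lemm}\label{vf}
Given $C_0$, put $\varpi=\min(1,\sigma/r)^{4C_0}$. Let $y\in U_{r^2}$,
$\varrho\le1$ and $M\ge r^{C_0}$. Let $V$ be a smooth $(1,0)$-field on
$D=B(y,2\varrho)\cap U_{r^2}$ with $|V|\le r^{-C_0}$ and
$\varpi|\dbar V|\le M/\varrho$. Assume that
\begin{equation}\label{pin}
|V(x)|\le M(\varrho/s)^{C_0}+Cs\sup_{B(x,s)}|\dbar V|
\qquad\text{whenever }B(x,s)\subset D,\ s\le\sigma(x)/2.
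\end{equation}
Then $\varpi(y)|V(y)|\le C_{\ep'}r^{-2\ep'}M$ for every $\ep'\in(0,1)$.
\end{lemm}

\begin{proof}
Put $l=2\varrho-d(y,\cdot)$ and
$H=\varpi\,(l/\varrho)^{C_0}\min(1,\sigma/l)^{\ep'}|V|$. It suffices to bound $H/M$.
Suppose that $\sup H/M\to\infty$ along a sequence, and choose $x$ with
$H(x)\ge\frac12\sup H$. The bound $|V|\le r^{-C_0}$ forces $\sigma(x)\ge r^{3/2}$,
and then \eqref{pin} forces $\sigma(x)/l(x)\to0$.

Rescale so that $\sigma(x)=|V(x)|=1$. In the limit we obtain a nonzero holomorphic
field on the regular part of a complete noncompact Ricci-flat space, with
$|V|\le C(\sigma^{-\ep'}+\sigma^{-4C_0-\ep'})$. For small $\alpha$, the function
$|V|^\alpha$ is subharmonic and locally in $L^6$. By Lemma \ref{vol}, its mean on
$B(x,R)$ tends to zero as $R\to\infty$. This contradicts (R).
\end{proof}

\section{Bounded Kodaira--Spencer forms}\label{s3}

\subsection{Lifting disks}

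\begin{lemm}\label{mot}
Let $W'\to W$ be a dominant morphism of irreducible varieties. After replacing both
by dense Zariski open subsets, it is surjective, and every holomorphic disk
$\gamma:\DD\to W$ lifts to $W'$ through any prescribed point over any $\gamma(t_0)$.
\end{lemm}

\begin{proof}
The property is stable under composition and under shrinking the base. Factoring the
extension of function fields, we are reduced to a finite étale cover, or to the
complement in $W\times\mathbb A^1$ of a hypersurface which is finite étale over $W$.
In the second case the deleted points form a holomorphic motion over $\DD$. It
extends to a holomorphic motion of $\CC$ by \cite{Sl}.
\end{proof}

We shall combine this with Landau's inequality: if $R:\DD\to\CC\setminus\{0,1\}$ is
holomorphic, then
\begin{equation}\label{lan}
|R'|\le C|R|\,\big(1+\big|\log|R|\big|\big)\qquad\text{on }\DD_{3/4}.
\end{equation}

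Let $Y^\circ\subset Y$ be a dense open set over which there is a simultaneous log
resolution $\tilde X\to X$, isomorphic over the smooth locus of $p$. Write $X^\ell$
for the fiber power. All disks will lie over $\KK\cap Y^\circ$. We pull the family
back to $\DD$ and call its fibers $X_t$. A \emph{lift} is a smooth $(1,0)$-field $v$
projecting to $\partial_t$. Its Kodaira--Spencer form is $\dbar v$, computed along
the fiber. We put $\dv v=\cL_v\mu/\mu$.

\subsection{Construction of the lifts}

\begin{prop}\label{tame}
Given $\ep$ and $\ell$, there is a dense Zariski open set $W\subset X^\ell$ with the
following property. For every disk $(x_1,\dots,x_\ell):\DD\to W$, every $|t|\le3/4$
and every $r\le r(\ep,\ell)$, there is a lift along $U_r\subset X_t$ such that
\begin{equation}\label{tm}
|\dbar v|+|\dv v|+|v|_\theta+|v\log\delta|\le r^{-\ep},\qquad
|\nabla\dbar v|+|\nabla\dv v|\le r^{-C},
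\end{equation}
and $|v(x_i)-\dot x_i|\le r$ whenever $x_i(t)\in U_r$. Moreover, up to a vertical
vector of length at most $1$, $v$ has norm at most $C_t|\log r|$ in the logarithmic
tangent bundle of $\tilde X$. Only $C_t$ depends on the disk and on $t$.
\end{prop}

\begin{proof}
\textit{Step 1. The tree.} Put $\rho_j=r^{j\ep}$ and $r_j=r^\ep\rho_j$ for
$1\le j\le\nu$, where $r^{C_1+1}\le r_\nu\le r^{C_1}$ and $C_1$ is large. The depth
$\nu$ does not depend on $r$. Let $N_j$ be a maximal $r_j$-separated subset of
$U_{r^2}$. A \emph{chain} is a sequence $(y_1,\dots,y_j)$ with $y_i\in N_i$ and
$d(y_i,y_{i+1})\le10r_i$. The chains form a tree whose root is the empty chain.

Let $y\in N_j$ with $j<\nu$. Let $z$ be the chart of Lemma \ref{chart} at scale
$\rho_j$, and let $T$ be standard affine coordinates on $\PP^N$ which are bounded on
its domain. In the symmetric algebra of $\CC^N$, put
$$Q(\zeta,T)=\prod_{z(x')=\zeta}\big(T-T(x')\big).$$
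This is holomorphic in $\zeta$ and polynomial in $T$, with bounded degree and
coefficients. Also $Q(z(x),T(x))=0$. We attach to $y$ the Taylor polynomial $\hat Q$
of $Q$ in $\zeta$ of degree $\lceil A/\ep\rceil$, with $A$ large. On $B(y,20r_j)$ we
have $|z|\le Cr^\ep$. In this range $\hat Q-Q=O(r^A)$ in $\mathcal C^1$.

To $y\in N_\nu$ we attach an affine function $z$ of $T$, with values in $\CC^n$,
such that $z(y)=0$ and $r_\nu dz_y$ is unitary. By \eqref{poly}, $r_\nu dz$ is
almost unitary on $B(y,10r_\nu)$.

\textit{Step 2. Moving the tree.} Let $W_0=X^\ell$, and let $W_j$ be the product of
$W_{j-1}$ with the affine space containing the data of level $j$. Let
$W_{\nu+1}=(W_\nu\times_YX)\times(\CC^n)^{\nu-1}$, with new variables $x$ and
$\zeta_j$. On $W_{\nu+1}$ consider the following rational functions, for all choices
of standard affine coordinates:
\begin{itemize}
\item the components of $\zeta_j$, $T(x)$, $T(x)-T(x_i)$ and
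$\hat Q_j(\zeta_j,T(x))$;
\item for the datum $z$ of level $\nu$, the components of $z(x)$ and the ratio
$R=(dz_1\wedge\dots\wedge dz_n)^m/\Omega$;
\item local generators of $\mathfrak n$, and the coordinates of a finite atlas of
$\tilde X$ adapted to the exceptional divisor, evaluated at $x$.
\end{itemize}
Remove the locus where a nonconstant one is undefined or equal to $0$ or $1$. Then
apply Lemma \ref{mot} down the tower. This defines $W\subset W_0$, independently of
$r$.

The fibers of the tower are irreducible. After an arbitrarily small perturbation of
the data, we can therefore choose for each chain a lift of our disk which passes
through its data at time $t$ and extends the lift chosen for its parent. For a leaf
and a general $x\in B(y_\nu,10r_\nu)$, we lift once more. Here we take $\zeta_j$
general, within $r^A$ of $z_j(x)$, and depending only on $x$ and $y_j$. This gives a
velocity $\dot x$.

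For a leaf $\fu$, let $v_\fu$ be the holomorphic lift which annihilates the moving
function $z$. By \eqref{lan}, $|v_\fu-\dot x|\le Cr_\nu$. Also
$\dot R/R=O(|\log r|)$, and $|\nabla\log R|\le C/r_\nu$ on $B(y_\nu,8r_\nu)$. Hence
$|\dv v_\fu|\le C|\log r|$ there. In the same way \eqref{lan} gives
$|v_\fu|_\theta\le C$, $|v_\fu\log\delta|\le C|\log r|$, and the logarithmic bound.
Letting $x\to x_i$, it gives $|v_\fu(x_i)-\dot x_i|\le Cr_\nu$.

\textit{Step 3. Two leaves with a common ancestor.} Suppose that two leaves agree up
to level $j$, with $1\le j<\nu$. Let $z,J,Q$ belong to their common point $y_j$. Let
$x\in U_{r^2}$ lie in both leaf balls, with $J(x)\ge r^{C_2}$, and put
$\xi=\dot x-\dot x'$. Along both lifts, \eqref{lan} shows that $\dot\zeta$ and
$\dot T$ are bounded, and that the derivative of $\hat Q(\zeta,T)$ is $O(r^{A/2})$.
The coefficients of $\hat Q$ move in the same way along both. Subtracting, and using
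$\partial_TQ\,dT=-\partial_\zeta Q\,dz$, we find
$$\partial_\zeta Q\,\big(\dot\zeta-\dot\zeta'-dz(\xi)\big)=O(r^{A/2}).$$
The map $z$ is injective on $B(x,r^C)$. By \eqref{poly}, the other points $x'$ of
$z^{-1}(z(x))$ satisfy $|T(x)-T(x')|\ge r^C$. Since
$\partial_\zeta Q\,dz=-dT\cdot\prod_{x'\ne x}(T(x)-T(x'))$, the map
$\partial_\zeta Q$ is bounded below by $r^C$. For $A$ large we obtain
$|dz(\xi)|\le C$. So the lifts of the two leaves differ at $x$ by at most
\begin{equation}\label{rhoJ}
C\rho_j/J(x).
\end{equation}

\textit{Step 4. Gluing.} For a chain $\fu$ of length $j<\nu$, define
$v_\fu=\sum\psi_\fc v_\fc$ on $B(y_j,8r_j)\cap U_{r^2}$, or on $U_{r^2}$ if $j=0$.
Here $\fc$ runs over the children of $\fu$. The $\psi_\fc$ form a partition of unity
supported in the balls of radius $2r_{j+1}$, with $|\nabla\psi_\fc|\le C/r_{j+1}$
and $|\nabla^2\psi_\fc|\le r^{-C}$.

Let $y$ lie in two supports. We apply Lemma \ref{vf} to $V=v_\fc-v_{\fc'}$, with
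$\varrho=r_{j+1}$. We claim that \eqref{pin} holds with $M=r^{-C\ep}\varrho$. Since
$|V|_\theta\le C$, we have $|V|\le C\sigma^{-C}$. This settles the cases $j=0$ and
$s\le r\varrho$. Otherwise, use Lemma \ref{chart} and Cartan's minimum modulus
theorem on a complex line of a coordinate ball. They give a circle in $B(x,s)$,
centered at $x$, on which $J\ge c(s/\rho_j)^C\ge r^{C_2}$. This fixes $C_2$. The
bound \eqref{rhoJ} holds for $V$ on that circle by convexity, and the
Cauchy--Pompeiu formula gives \eqref{pin}.

Let $K_j$ be the supremum of $\varpi(|\dbar v_\fu|+|\dv v_\fu|)$ over chains of
length $j$. As $\sum\nabla\psi_\fc=0$, the new terms involve only the differences
$V$. So Lemma \ref{vf}, with $M=(K_{j+1}+r^{-C\ep})\cdot2\varrho$, gives
$$K_j\le Cr^{-\ep/\nu}\big(K_{j+1}+r^{-C\ep}\big).$$
Thus $K_0\le r^{-C\ep}$, and $\varpi=1$ on $U_r$. The second bound in \eqref{tm} is
clear from the construction. The remaining bounds are preserved by convex
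combinations. We finally replace $\ep$ by $\ep/C$.
\end{proof}

\subsection{The first derivative of the metric}

\begin{prop}\label{good}
After shrinking $W$, the following holds over every disk in $W$. On the smooth
locus, $\om_t$ is $\mathcal C^1$ in $t\in\DD_{3/4}$ with values in
$\mathcal C^\infty_{\rm loc}$. There is a smooth lift on $\{\delta>r,\ |t|<1/2\}$
with $|v(x_i)-\dot x_i|\le r$ and
\begin{equation}\label{gd}
|\dbar v|+|\cL_v\om|+|\dv v|+|v|_\theta+|v\log\delta|\le r^{-\ep}.
\end{equation}
\end{prop}

\begin{proof}
If $\vp$ were differentiable, with $u_v=v\vp$, we would have $\cL_v\om=da_v$, where
\begin{equation}\label{lin}
a_v=\iota_v\theta+i\dbar u_v-i\partial\vp(\dbar v),\qquad
\Lambda da_v=\lambda u_v+c_*+\dv v.
\end{equation}
This is the linearized equation of \cite[\S2.2]{CGP}. We regard it as an equation
for $u_v$. It does not depend on $v$ if we set $u_v-u_{v'}=(v-v')\vp$, and then
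$a_v-a_{v'}=\iota_{v-v'}\om$. The form $a_v$ has type $(0,1)$, and $\dbar a_v$ is
the contraction of $\dbar v$ with $\om$.

\textit{Step 1. A good solution.} Let $r_j=r^{2^j}$, and let $v_j$ be given by
Proposition \ref{tame} on $U_{r_j}$. Multiply the known terms of \eqref{lin} by
$\chi_{r_j}$. By \eqref{riesz} we get a solution $u_j$ on $U_{3r_j}$, of norm at
most $Cr_j^{-\ep}$ in $W^{1,4n}(Z)$. Lemma \ref{vf} with $\varrho=1$ gives
$|v_{j+1}-v_j|\le r_j^{-3\ep}$ on $U_{\sqrt{r_j}}$. On this set
$u_{j+1}-u_j-(v_{j+1}-v_j)\vp$ solves the homogeneous equation and is
$O(r_j^{-3\ep})$. By Lemma \ref{uniq}, it is $O(r_j^{1/9})$ on $U_{r_j^{\kappa/2}}$,
up to a constant if $\lambda=0$. Summing, we get a solution on $Z^\reg$ with
\begin{equation}\label{can}
|c_*|+\lambda\|u_{v_j}\|_{L^\infty}+\|\nabla u_{v_j}\|_{L^{4n}}\le Cr_j^{-\ep}
\qquad\text{on }U_{r_j^{\kappa/2}}.
\end{equation}
Proposition \ref{sch} now gives $|da_{v_0}|\le r^{-C\ep}$ on $U_{r^\alpha}$.

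\textit{Step 2. It is the true derivative.} Work on $\tilde X$ over a small disk.
Add a small Kähler form to $\theta$, and replace each factor $|s|^{2a}$ of $\mu$ by
$(|s|^2+\tau)^a$. The regularized potentials are smooth and uniformly bounded, and
they converge smoothly on the regular part of each fiber \cite{EGZ,DGG}. Let $\Theta$
be the corresponding closed form on the total space, $c(\Theta)$ its geodesic
curvature, and $\xi$ a smooth logarithmic lift. Then
$\Theta(\xi,\bar\xi)=|a_\xi|^2+c(\Theta)$.

Multiply by a test function $\psi(t)\ge0$ and integrate against
$\Theta^n\wedge i\,dt\wedge d\bar t$. The term $c(\Theta)$ gives a multiple of
$\int\psi\,\Theta^{n+1}$. This is bounded, as one sees by moving $\partial\dbar$
onto $\psi$. On the left we integrate by parts twice. Logarithmic derivatives of the
regularized measure are bounded by a multiple of that measure. When $\lambda>0$ we
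also use
$e^{\lambda\vp}\partial\dbar\vp=\lambda^{-1}\partial\dbar e^{\lambda\vp}
-\lambda e^{\lambda\vp}\partial\vp\wedge\dbar\vp$. We obtain a uniform bound for
$\int\psi\,(|a_\xi|^2+\lambda|\xi\vp|^2)$. The same integration by parts on a fiber
shows that vertical logarithmic fields lie in $L^2(\om)$.

Pass to the limit. Then $\om_t$ has a weak $t$-derivative, given for almost every
$t$ by a form $a_\xi\in L^2$ with the prescribed values of $\dbar a_\xi$ and
$\Lambda da_\xi$, and $\lambda\xi\vp\in L^2$. The last assertion of Proposition
\ref{tame} gives $\|v_j-\xi\|_{L^2}=O(|\log r_j|)$. By \eqref{can} and Lemma
\ref{liou}, the weak derivative is the form $da_v$ of Step 1.

\textit{Step 3. Continuity.} Let $t_i\to t$. A lift satisfying \eqref{tm} at $t$,
extended smoothly, satisfies the same bounds up to a factor $2$ on
$U_{r^\alpha}\subset X_{t_i}$ for large $i$. By Lemma \ref{vf}, it is
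$r^{-C\ep}$-close to the lifts used on $X_{t_i}$, after decreasing $\alpha$. So the
solutions of Step 1 subconverge, and any limit satisfies \eqref{can} up to a change
of exponents. Lemma \ref{liou} identifies the limit. Hence $\om_t$ is
$\mathcal C^1$. The required inequalities are open and convex, so the lifts can be
glued by a partition of unity in $t$. We finally rename $r$ and $\ep$.
\end{proof}

\section{Almost isometric trivializations}\label{s4}

Let $\Psi$ be a local diffeomorphism between fibers. Its \emph{distortion} is the
sum of
$$|\Psi^*g-g|,\quad|\dbar\Psi|,\quad d_{\PP^N}(\Psi x,x),\quad
\big|(\partial\Psi)^*\Omega/\Omega-1\big|,\quad
\big|\log(\delta\circ\Psi/\delta)\big|.$$
Here $g$ is the Riemannian metric, and nearby fibers of $L$ are identified by
orthogonal projection. Small distortions add under composition, up to a constant.
Put $K=r^{-\ep}$ and $\eta=r^\ep$. The flow of a lift satisfying \eqref{gd} over a
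segment $[0,t]$ has distortion $O(K|t|)$. We also need to control the dependence on
$\arg t$, and this requires a second tree.

\begin{lemm}\label{loc}
Let $v$ satisfy \eqref{gd} on $B(x,2s)\subset X_{t_0}$, with $s\le c\sigma(x)$.
There are holomorphic coordinates $(z,t)$ on the total space near $B(x,s)$ such that
at $t_0$ we have $|v-\partial_t|\le CKs$ and $|\dv\partial_t|\le CK$. After
rescaling to unit radius, $g$ is $O(s/\sigma)$-close to the Euclidean metric and
$\partial_tg=O(K)$, in every $\mathcal C^k$.
\end{lemm}

\begin{proof}
Extend coordinates from the fiber. Solving a $\dbar$-equation on a ball, write
$vz=h+O(Ks)$ with $h$ holomorphic, and replace $z$ by $z-(t-t_0)h$. By Caccioppoli's
inequality, $\nabla(v-\partial_t)$ has quadratic mean $O(K)$. So does
$\partial_t\om$. This closed form solves the linearized Einstein equation, which is
elliptic, and the estimates follow.
\end{proof}

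\begin{prop}\label{triv}
There is a dense Zariski open set $X_\ep\subset X$ with the following property. Let
$x_0:\DD\to X_\ep$ be a disk with $x_0(0)\in U_\tau$, where $r\le\tau\le1$. Then
there are maps $F_t:U_r\subset X_0\to X_t^\reg$ for $|t|<r^{4\ep}$, smooth in $x$
and $\mathcal C^1$ in $t$, such that with $\varsigma=\eta\min(\sigma,\tau)$:
\begin{itemize}
\item[(a)] The first four terms of the distortion are $O(\eta)$, and
$|\nabla dF_t|\le C\eta/\varsigma$.
\item[(b)] The vertical field $W=(\partial_{\bar t}F_t)^{1,0}$ satisfies
$|W|+\varsigma|\nabla W|\le CK$.
\item[(c)] At $x_0(0)$ we have $|W|+d(F_t,x_0(t))\le C\tau$.
\item[(d)] If $|f|\le1$ on $X_t$, then
$\int\chi_\tau F_t^*(f\mu)=\int_{X_t}f\mu+O(\tau^\alpha)$.
\end{itemize}
\end{prop}

\begin{proof}
\textit{Step 1. Moving points.} Choose $r_*=r^C$ much smaller than
$\inf_{U_{r/2}}\delta$. Put $r_0=\operatorname{diam}X_0$ and $r_j=r^{j\ep}$ for
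$1\le j\le\nu$, where $r_\nu$ is a large fixed power of $r_*$. Form chains
$(y_0,\dots,y_j)$ as before from nets in $\{\delta>r_*\}$, now with $y_0=x_0(0)$. To
each leaf add the $n$ points $\exp_{y_\nu}(r_\nu e_i)$, for a unitary frame $(e_i)$.

Take the open subset of $X^{\nu+n+1}$ given by Proposition \ref{good}, with $\ep/C$
in place of $\ep$. Apply Lemma \ref{mot} to the successive projections. This defines
$X_\ep$. After a small perturbation, all chains move holomorphically and compatibly
with their parents. For each leaf $\fc$ we get a lift $v_\fc$ on
$\{\delta>r_\nu\}$. It satisfies \eqref{gd}, and it agrees up to $r_\nu$ with the
velocities of the points of $\fc$.

By (P), the flow of $v_\fc$ increases distances in $\{\delta>r_*/4\}$ at most by a
constant factor, and the points of $\fc$ follow it up to $O(r_\nu)$. A vertical
field satisfies $|\nabla V|\le C(|\dbar V|+|\cL_V\om|)$. So if $\fc$ and $\fc'$
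agree up to level $j$, (P) gives on the same region
\begin{equation}\label{korn}
|v_\fc-v_{\fc'}|\le CK\big(d(\cdot,y_i(t))+r_\nu\big)\qquad(0\le i\le j).
\end{equation}

\textit{Step 2. Gluing trajectories.} Put
$\varrho_j=\min(r_j,d(\cdot,y_0)+r_\nu)$. For each chain $\fu$ of length $j$ we
construct a $\mathcal C^1$ family $F^\fu_t$ on
$B(y_j,5r_j)\cap\{\delta>2^{\nu-j}r_*\}$, with $F^\fu_0=\mathrm{id}$. It will have
distortion $O(|t|Kr^{-\ep})$. Its velocity in each real direction will be within
$CK\varrho_j$ of the one given by $v_\fc$, for every leaf $\fc$ extending $\fu$.

For a leaf, take $\exp_{y_\nu(t)}\circ A_t\circ\exp_{y_\nu}^{-1}$, where $A_t$ is
the complex linear map which follows the $n$ extra points. In the coordinates of
Lemma \ref{loc} at scale $100r_\nu$, the $n+1$ points and the metric vary at
rescaled speed $O(K)$. So does this map, in $\mathcal C^1$. The assertions follow.

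For $j<\nu$ we use Hurewicz's patching of path liftings. Let $(\psi_i)$ be a
partition of unity attached to the children $\fu_i$, as in \S\ref{s3}, and let
$\tau_i=\psi_1+\dots+\psi_i$. Starting from $x$, follow for $i=1,2,\dots$ the
trajectory of $F^{\fu_i}$ while the base point moves from $\tau_{i-1}(x)t$ to
$\tau_i(x)t$. The endpoint is $F^\fu_t(x)$.

To estimate it, fix a child $\fu'$ which occurs at $x$. Define $G^i_t$ by
$F^{\fu'}_t\circ G^i_t=F^{\fu_i}_t$ and $G^i_0=\mathrm{id}$. By induction and
\eqref{korn}, $G^i_t$ and its inverse have speed $O(K\varrho_j)$. They move points
by much less than $r_{j+1}$ and almost preserve $\delta$, so they are defined where
needed. We have
$$F^\fu_t=F^{\fu'}_t\circ\prod_iG^i_{\tau_it}\circ(G^i_{\tau_{i-1}t})^{-1},$$
with a bounded number of nontrivial factors. This gives the velocity estimate.
Differentiating the $\tau_i$ contributes $O(|t|Kr_j/r_{j+1})$ to the distortion, as
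required.

\textit{Step 3. Smoothing.} Let $F_t$ be the family attached to the root. Applying
\cite{An} to the pulled back Einstein metric, we get $\sigma\circ F_t\ge c\sigma$.
We replace $F_t(x)$ by the center of mass \cite{Ka} of $F_t$ for a smooth radial
kernel around $x$, whose radius is a smooth function comparable to $\varsigma$.

Use the coordinates of Lemma \ref{loc}, rescaled by $\varsigma$. By \cite{Jo}, $F_t$
is $O(\eta)$-close to a unitary affine map, uniformly and in $W^{1,2}$. The center of
mass depends smoothly on $F_t\in\mathcal C^0$ and on the metrics, with values in
$\mathcal C^2$. It reproduces affine maps when the metrics are flat. This gives (a).
The old velocity in these coordinates is $O(K\varrho_0+K\varsigma)$ before
rescaling, which gives (b) and (c).

Finally, join the inclusion to the old map through the family, and the old map to
the new one by geodesics. Along this homotopy
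$c\sigma\le\sigma\circ F\le C\sigma^\alpha$, by \eqref{poly}. So $F_t$, restricted
to $U_{3\tau}$, has degree one over $\{\sigma>C\tau^\alpha\}$. The complement of
this set and its preimage have volume $O(\tau^\alpha)$. This gives (d).
\end{proof}

\section{The complexified Monge--Ampère equation}\label{s5}

\subsection{Approximation by analytic functions}
Put $s=r^{\kappa/2}$ and $\tau=s^{\kappa/2}$.

\begin{prop}\label{an}
Let $x_0:\DD\to X_\ep$ be a disk with $x_0(0)\in U_\tau$. There is a holomorphic
function $\mathsf H$ on the bidisk of radius $r^{4\ep}/2$ such that
$|\mathsf H|\le C$ and $|\vp(x_0(t))-\mathsf H(t,\bar t)|\le Cr^\alpha$.
\end{prop}

\begin{proof}
We work on $Z=X_0$, with Hölder norms at scale $r^2$.

\textit{Step 1. The data.} Let $|t|,|t'|<r^{4\ep}$. Let $\Pi$ be the projection of
complex $1$-forms onto $F_{t'}^*\Lambda^{0,1}$ along $F_t^*\Lambda^{1,0}$, and let
$\Pi_0$ be the usual projection onto $\Lambda^{0,1}$. Lift $x$ to
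$\hat x\in\CC^{N+1}$, and lift $F_t(x),F_{t'}(x)$ to vectors $z,z'$ with
$\langle z,\hat x\rangle=\langle z',\hat x\rangle=|\hat x|^2$. The form
$$b=i\frac{\langle z,dz'\rangle}{\langle z,z'\rangle}
-i\frac{\langle\hat x,d\hat x\rangle}{|\hat x|^2}$$
is globally defined. The form $\theta_{t,t'}=\theta+db$ is the pull-back of
$i\partial_z\dbar_{z'}\log\langle z,z'\rangle$. Similarly,
$F_t^*\Omega\otimes\overline{F_{t'}^*\Omega}\,\langle z,z'\rangle^{m\lambda}$ is
close to $\mu^m$. Let $\mu_{t,t'}=e^h\mu$ be its $m$-th root close to $\mu$. By
Proposition \ref{triv},
\begin{equation}\label{data}
\|\Pi-\Pi_0\|+\|b\|+\|h\|\le C\eta,\qquad
|\partial_{\bar t}\Pi|+|\partial_{\bar t}b|+|\partial_{\bar t}h|\le CK/\varsigma.
\end{equation}
The same holds with $\partial_{t'}$ in place of $\partial_{\bar t}$.

\textit{Step 2. Solving a truncated equation.} For a complex function $u$ on $Z$,
put $\psi=\vp_0+u$ and
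$$a=i\dbar u+\chi_r\big(b+i(\Pi-\Pi_0)d\psi\big),\qquad\beta=da,\qquad
l=\lambda u+c_*.$$
On $U_{3r}$ we have $\om+\beta=\theta_{t,t'}+i\,d\Pi d\psi$. This form has type
$(1,1)$ for the splitting which defines $\Pi$, because both summands are integrable.
So the $(2,0)$ and $(0,2)$ parts of $\beta$ are given by $E(\om+\beta)$, with
$\|E\|\le C\eta$. We solve
\begin{equation}\label{trunc}
\Lambda\beta-l=\chi_s\mathcal N,\qquad
\mathcal N=\big(e^{l+h}-1-l\big)-\Big(\frac{(\om+\beta)^n}{\om^n}-1-\Lambda\beta\Big).
\end{equation}
Let $f$ be supported in $U_{2s}$, with $\|f\|\le\eta^{1/2}$. By \eqref{riesz} and a
Neumann series, the equation $\Lambda\beta-l=f$ has a unique normalized solution,
with $\|u\|_{W^{1,q}}+|c_*|\le C_q(\eta+\|f\|)$ for any fixed $q$. Proposition
\ref{sch}, applied with $\ep/10$, gives
$\|\beta\|_{U_s}\le C\eta^{-1/10}(\eta+\|f\|)$. The same estimates hold for
differences, without the term $\eta$. Therefore $f\mapsto\chi_s\mathcal N$ is a
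contraction.

Its fixed point is $\mathcal C^1$ in $(t,t')$, and $|\beta|\le\eta^{1/3}$ on $U_s$.
The $W^{1,q}$ bound with $q$ large and the Schauder estimate at scale $r^2$ give
$|d\psi|\le CK$ on $U_{2r}$. On $U_{3s}$, the function $\psi$ is smooth and
\begin{equation}\label{cma}
(\theta_{t,t'}+i\,d\Pi d\psi)^n=e^{\lambda\psi+c_0+c_*}\mu_{t,t'}.
\end{equation}
The difference $w$ of two solutions of \eqref{cma} whose forms are close to $\om$
satisfies an equation of the type considered in Lemma \ref{uniq}. Indeed, its
left-hand side is $d\big(i(\Pi-\frac12)dw\wedge S\big)$, with $S$ closed and close
to $n\om^{n-1}$. The same is true of the linearization of \eqref{cma}.

Define $\mathsf M(t,t')=\psi(x_0(0))$ if $\lambda>0$. If $\lambda=0$, subtract from
this the average $\int\chi_\tau\psi\,\mu_{t,t'}/\int\chi_\tau\mu_{t,t'}$. For
$t'=t$, the bounded function $\vp_t\circ F_t$ also solves \eqref{cma}. Lemma
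\ref{uniq} and Proposition \ref{triv}(c,d) give
\begin{equation}\label{diag}
\mathsf M(t,t)=\vp(x_0(t))+O(r^\alpha).
\end{equation}

\textit{Step 3. Almost holomorphicity.} Let a dot denote $\partial_{\bar t}$, and
put $M=K^3/\tau$. By Lemma \ref{vol}, $\sigma^{-1}$ is bounded in $L^3$. So
\eqref{data} gives
$\|\dot a-i\dbar\dot u\|_{L^3}\le C\eta\|\nabla\dot u\|_{L^3}+CM$. Differentiate
\eqref{trunc}. The term of highest order on the right is
$$\chi_s\,d\dot a\wedge S'=d(\chi_s\dot a\wedge S')-d\chi_s\wedge\dot a\wedge S',$$
with $S'$ closed and $O(\eta^{1/3})$. By (H) with $q=3/2$, its norm in $W^{-1,3}$ is
at most $C\eta^{1/3}\|\dot a\|_{L^3}$. Hence \eqref{riesz} gives
$\|\dot u\|_{W^{1,3}}\le CM$.

Let $\tilde W$ be the complex vector field with $(dF_t\tilde W)^{1,0}=W$ and
$(dF_{t'}\tilde W)^{0,1}=0$. For holomorphic fiber coordinates $\zeta$, the operator
$\partial_{\bar t}-\cL_{\tilde W}$ annihilates $\zeta\circ F_t$,
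$\bar\zeta\circ F_{t'}$, $t$ and $\bar t'$. The data $\Pi$, $\theta_{t,t'}$ and
$\mu_{t,t'}$ are holomorphic expressions in these functions and their differentials.
So they are annihilated too. Thus $w=\dot\psi-\tilde W\psi$ solves the linearization
of \eqref{cma}. Since $|\tilde W\psi|\le CK^2$, Lemma \ref{uniq} gives
$w=O(s^{1/4}M)=O(r^\alpha)$ on $U_\tau$, up to a constant if $\lambda=0$.

At $x_0(0)$ we have $|\tilde W\psi|\le CK\tau$. If $\lambda=0$, the constant cancels
in $\dot{\mathsf M}$, and by Stokes' formula the Lie derivatives contribute
$O(K\int|\nabla\chi_\tau|)$ to the average. In both cases
$\partial_{\bar t}\mathsf M=O(r^\alpha)$. Symmetrically,
$\partial_{t'}\mathsf M=O(r^\alpha)$. By the Cauchy--Pompeiu formula in each
variable, $\mathsf M$ is within $Cr^\alpha$ of a holomorphic function of
$(t,\bar t')$. We conclude by \eqref{diag}.
\end{proof}

\subsection{Proofs of the main results}

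\begin{proof}[Proof of Theorem \ref{B}]
Consider the pairs $(x,x_0)\in X^2$ such that $x_0\in X_\ep$ and the nonconstant
components of $T(x)$ and $T(x)-T(x_0)$ avoid $0,1,\infty$, in all standard affine
coordinates. Lemma \ref{mot}, applied to the first projection, defines $X_k$.

Let $\gamma$ be a disk in $X_k$. Recenter it at an arbitrary point of $\DD_{2/3}$.
For each small $r$, choose a general point of $U_\tau$ within $C\tau$ of $\gamma(0)$.
Lift $\gamma$ to a disk $(\gamma,x_0)$ through this point. By \eqref{grad} and
\eqref{lan}, $d_{\PP^N}(\gamma(t),x_0(t))\le C\tau$ for $|t|\le r^{4\ep}$. Lemma
\ref{hold} and Proposition \ref{an} give
$\vp(\gamma(t))=\mathsf H(t,\bar t)+O(r^\alpha)$.

Put $\varrho=r^{8\ep}$. By Cauchy's estimates, on $\{|t|\le\varrho\}$ the function
$\vp\circ\gamma$ is within $C\varrho^{\alpha/(8\ep)}$ of a polynomial of degree
$\lceil\alpha/\ep\rceil$. This holds uniformly for all centers and all small
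$\varrho$. By Campanato's characterization of Hölder spaces, $\vp\circ\gamma$ is
bounded in $\mathcal C^k(\DD_{1/2})$ for $k<\alpha/(8\ep)$. Since $\alpha$ does not
depend on $\ep$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Enlarge $\KK$, and apply Theorem \ref{B} with an integer $k'$ much larger than $k$.
Take a resolution of $X$ on which the complement of $X_{k'}$ becomes an snc divisor
$D$, given locally by $z_1\cdots z_l=0$. For $z\notin D$ and small $\zeta$, put
$$\Phi(\zeta)=\vp(z_1e^{\zeta_1},\dots,z_le^{\zeta_l},z_{l+1}+\zeta_{l+1},\dots).$$
These functions are uniformly $\mathcal C^{k'}$ in each variable $\zeta_j$. By the
Fourier transform and Sobolev's embedding, they are uniformly $\mathcal C^{2k+2}$.
By Lemma \ref{hold}, their oscillation in $\zeta_j$ is $O(|z_j|^\alpha)$ for
$j\le l$. By interpolation, a derivative of order at most $k+1$ which involves
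$\zeta_j$ or $\bar\zeta_j$ is $O(|z_j|^{\alpha/2})$.

Substitute $z_j=w_j^e$ for $j\le l$, with $e\alpha\ge2(k+1)$. The resulting
continuous function has bounded derivatives up to order $k+1$ off the coordinate
hyperplanes. So it is $\mathcal C^k$. Let $X'$ be a Kawamata cover on which the
pull-back of each component of $D$ is divisible by $e$. Locally, the covering map
factors holomorphically through the substitution. Hence $\vp\circ\pi$ is
$\mathcal C^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Fix $k$. For $z$ in a set filling half of the coordinate ball, the points $(z,t)$
with $t\ne0$ small lie in $X_k$. For these $z$, Theorem \ref{B} shows that the $k$-th
differences of $\vp$ in $\log t$, with step $h$, are $O(|h|^k)$. By analytic elliptic
regularity, the functions $\vp(\cdot,t)$ have bounded holomorphic extensions to a
fixed complex neighborhood of the ball. By the two-constants theorem, the
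differences are $O(|h|^{ck})$ on a smaller complex neighborhood, with $c$ independent
of $k$. As $k$ is arbitrary, every derivative of $\vp$ in $(z,\log t)$ exists and is
bounded for $t$ small enough. We conclude by interpolation with Lemma \ref{hold}.
\end{proof}

\end{document}
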